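\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\ba}{\backslash}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Galois invariance of the central vanishing of Rankin $L$-functions over solvable extensions of totally real fields}
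\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\textbf{1.} Consider two cuspidal representations $\pi$ of $\GL(r,\A_F)$ and $\rho$ of $\GL(t,\A_F)$ over a number field $F$, both regular algebraic in the sense of Clozel \cite{Cl}. An automorphism $a$ of $\C$ carries them to representations $a(\pi)$, $a(\rho)$ of the same kind. Up to a shift, $L(s,\pi\times\rho)$ is expected to be the $L$-function of a motive, and Deligne's conjecture on critical values \cite{Del} then predicts the following.

\vspace{2mm}

\noindent\textbf{Conjecture.} \textit{For $s_0\in\frac{r+t}{2}+\Z$ and $a\in\Aut(\C)$,}
$$
L(s_0,\pi\times\rho)=0\iff L(s_0,a(\pi)\times a(\rho))=0 .
$$

Our $L$-functions are complete. The statement has content only when $s_0$ is the centre of the functional equation, which is then a critical point.

\vspace{2mm}

\noindent\textbf{2.} Clozel and Kret \cite[Theorem 3.2]{CK} proved the conjecture when $F$ is totally real, $\pi$ and $\rho$ are self-dual, $r$ is even, $t$ is odd, $\pi$ is \emph{superregular} and $\pi,\rho$ are \emph{disjoint}. If $(p_i)$ and $(q_j)$ are the infinitesimal characters of $\pi$ and $\tilde\rho$ at an embedding of $F$, the last two conditions read
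$$
|p_i-p_{i'}|\ge 2\quad(i\neq i'),\qquad |p_i-q_j|\ge 3/2 .
$$
With Ta\"ibi \cite{CKT} they have since treated self-dual and conjugate self-dual pairs over any number field, still under these two conditions. Both papers use the endoscopic classification for classical groups.

Disjointness means that the centre is not the only critical point. Under this assumption the conjecture is also part of the theorems on ratios of critical values of Harder and Raghuram \cite{HR} ($F$ totally real, $rt$ even) and of Raghuram \cite{Ra2} ($F$ totally imaginary, where the assertion is due to M{\oe}glin). When the centre is the only critical point, the results known to us concern special pairs: for instance $t=r-1$ with interlacing weights \cite{KMS,Ra1,LLS}, or $t=1$ and $\pi$ with a Shalika model \cite{GR}. See also \cite{GHL} for conjugate self-dual pairs over CM fields, under hypotheses of regularity or non-vanishing.

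\vspace{2mm}

\noindent\textbf{3.} We remove every hypothesis on the representations. An extension of number fields is called \emph{solvable} if its Galois closure has a solvable group.

\vspace{2mm}

\noindent\textbf{Theorem \ref{main}.} \textit{Assume $F$ is totally real or, more generally, a solvable extension of a totally real field. Then the Conjecture holds for all $r,t\ge1$ and all regular algebraic cuspidal $\pi$, $\rho$.}

\vspace{2mm}

Self-duality, parity, superregularity and disjointness have all disappeared. The theorem applies, for example, when $r+t$ is odd and $\pi$, $\rho$ have cohomology with trivial coefficients; such a pair is never disjoint. For $t=1$ it settles the case of standard $L$-functions. The fields allowed include all number fields of degree at most $4$ and all those generated by radicals.

\vspace{2mm}

\noindent\textbf{4.} Over the remaining fields we obtain a partial result. Here is its statement for the ranks considered in \cite{CK}.

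\vspace{2mm}

\noindent\textbf{Theorem \ref{sep}} (special case)\textbf{.} \textit{Let $F$ be any number field, $r$ even, $t$ odd, and $\pi$, $\rho$ unitary, regular algebraic and cuspidal. Suppose that at each embedding, whenever $x-\frac12$ and $x+\frac12$ both belong to one of the sets $\{p_i\}$, $\{q_j\}$, the number $x$ belongs to the other. Then the Conjecture holds for $(\pi,\rho)$.}

\vspace{2mm}

In particular it holds, without self-duality or disjointness, if all the gaps among the $p_i$ and among the $q_j$ are at least $2$.

\vspace{2mm}

\noindent\textbf{5.} The residual representations used in \cite{CK} have a singular infinitesimal character as soon as disjointness fails, so we argue differently. Assuming $L(1/2,\pi\times\rho)\ne0$, we enlarge $\pi$ and $\rho$ to sums of cuspidal representations
$$
\Pi=\pi\boxplus\cdots,\qquad \Sigma=\rho\boxplus\cdots
$$
of degrees $N+1$ and $N$, whose infinitesimal characters interlace and for which $L(1/2,\Pi\times\Sigma)\neq0$.

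In Chapter~2 we show that the last property is topological, and so is preserved by $\Aut(\C)$. The modular symbol for $\GL(N+1)\times\GL(N)$ diverges here, both classes being Eisenstein. A Hecke operator of the smaller group, at a single prime, makes it converge and also annihilates the part of the boundary cohomology which would make it ambiguous.

The added summands must not introduce a zero. A gap of length at least $2$ can be filled by a non-unitary summand, which contributes $L$-values to the right of the critical strip or on its edge. For a gap of length $1$ we need new central values to be non-zero. They are provided in Chapter~3 by Poincar\'e series on a large symplectic group; this is where the hypothesis on $F$ enters. Chapter~4 combines the two results.

Several of the ideas are borrowed. The completion of the smaller representation to an Eisenstein series appears in the work of Mahnkopf \cite{Ma}, Grobner and Harris \cite{GH} and Chen \cite{Ch}, and auxiliary representations with non-zero central values are used in \cite{GHL}. Modular symbols of Eisenstein classes are classical for $\GL(2)$ \cite{St}, and Ichino and Yamana \cite{IY} regularised the period analytically in every rank. The integral of Chapter~3 is due to Ginzburg, Rallis and Soudry \cite{GRS}. Poincar\'e series with a non-zero period occur in \cite{PS}, and Prasad \cite{Pr} deduced non-vanishing theorems from the existence of such periods.

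\vspace{2mm}

\noindent\textbf{Caveat.} We do not prove the whole Conjecture over an arbitrary field (see \S\ref{rem}); for fields outside Theorem~\ref{main}, neither of Theorem~\ref{sep} and \cite{CKT} contains the other. We say nothing about the order of vanishing. Arthur's classification is not used: the generic transfer of \cite{CKPS} suffices.

\section{Regular representations of $\GL(n)$ and their conjugates}

\subsection{}\label{conj}
Let $F$ be a number field and $\A=\A_F$. We write $[G]=G(F)\ba G(\A)$, $\pi[s]=\pi\otimes|\det|^s$, and $\ind$ for normalised induction. At an unramified prime $v$, of norm $q_v$, the Hecke matrix $t_v(\pi)$ is viewed as the multiset of its eigenvalues.

A \emph{sum} is a formal sum $\Pi=\pi_1\boxplus\dots\boxplus\pi_k$ of cuspidal representations of linear groups. It is \emph{unitary} if all the $\pi_i$ are. Its degree, local parameters, Hecke matrices and $L$-functions are defined by additivity. For an embedding $\iota:F\to\C$, the restriction to $\C^\times$ of the parameter of $\Pi$ at $\iota$ is a sum of characters $z^{x_i}\bar z^{y_i}$. The $x_i$ are the \emph{exponents} of $\Pi$ at $\iota$, and form a multiset $\Ex_\iota(\Pi)$; the $y_i$ form $\Ex_{\bar\iota}(\Pi)$. We call $\Pi$ \emph{regular of class} $\epsilon\in\{0,\frac12\}$ if, for every $\iota$, its exponents are distinct and lie in $\epsilon+\Z$. A cuspidal representation of $\GL(n,\A)$ is regular algebraic when it is regular of class $\frac{n-1}2$ modulo $\Z$.

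Let $\pi$ be cuspidal and regular of class $\epsilon$. By purity \cite[Lemme 4.9]{Cl}, $x_i+y_i$ is an integer $w(\pi)$ independent of $i$ and $\iota$, and $\pi[-w(\pi)/2]$ is unitary. Choose $e\in\frac12\Z$ such that $\pi[e]$ is algebraic, and set
$$
{}^a\pi=a(\pi[e])[-e]\qquad(a\in\Aut(\C)).
$$
This does not depend on $e$. By \cite[Th\'eor\`eme 3.13]{Cl}, ${}^a\pi$ is cuspidal and regular of class $\epsilon$, and
\begin{equation}\label{gal}
\Ex_{a\iota}({}^a\pi)=\Ex_\iota(\pi),\qquad q_v^{\epsilon}\,t_v({}^a\pi)=a\big(q_v^{\epsilon}\,t_v(\pi)\big).
\end{equation}
Conjugation preserves $w(\pi)$ and commutes with duality and with $\pi\mapsto\pi[1/2]$. It extends to regular sums, summand by summand.

\subsection{}\label{RS}
We shall use the following facts about unitary cuspidal $\pi$, $\rho$ \cite{JS,MW1,Sh1}. The function $L(s,\pi\times\rho)$ has a pole at $s$ only if $\pi[s]$ or $\pi[s-1]$ is isomorphic to $\tilde\rho$, and it has no zero outside the strip $0<\Re(s)<1$. The eigenvalues $\alpha$ of $t_v(\pi)$ satisfy
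\begin{equation}\label{JSbound}
q_v^{-1/2}<|\alpha|<q_v^{1/2}.
\end{equation}
Finally, the summands of any sum are determined by its Hecke matrices at almost all primes.

For unitary sums $\Pi$, $\Sigma$, it follows that $L(1/2,\Pi\times\Sigma)$ is a product of finite numbers $L(1/2,\pi_i\times\rho_j)$, and is non-zero if and only if they all are. The same is true of the partial $L$-functions $L^S$. Since local factors have no zeros, $L^S(1/2,\Pi\times\Sigma)\ne0$ implies $L(1/2,\Pi\times\Sigma)\neq0$.

\subsection{}\label{elem}
Let $F_1$ be the largest subfield of $F$ which is totally real or CM. A regular unitary cuspidal representation $\theta$ is \emph{elementary} if it is a Hecke character or, when $F_1$ is totally real, the automorphic induction to $\GL(2)$ of a Hecke character of $F(\sqrt{-1})$. Elementary representations are tempered everywhere. They remain elementary after conjugation, dualisation, or twisting by a character of finite order.

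If $\Pi$ is a unitary sum, quadratic base change and automorphic induction \cite{AC} provide a unitary sum $\theta\otimes\Pi$. Its Hecke matrices are $t_v(\theta)\otimes t_v(\Pi)$ almost everywhere, and its exponents are the sums of an exponent of $\theta$ and an exponent of $\Pi$.

A family $(C_\iota)$ of finite subsets of $\epsilon+\Z$, all of the same cardinality, is \emph{admissible} if $C_\iota$ depends only on $\iota|_{F_1}$ and $C_{\bar\iota}=-C_\iota$.

\begin{lemma}\label{adm}
The exponents of a regular unitary sum form an admissible family. Every admissible family is the family of exponents of a sum of elementary representations.
\end{lemma}

Let $c$ be complex conjugation and $\pi$ a regular unitary cuspidal representation. Purity for ${}^a\pi$, with \eqref{gal}, gives $\Ex_{a^{-1}ca\iota}(\pi)=-\Ex_\iota(\pi)$. The products of two conjugates of $c$ topologically generate $\Gal(\bar\Q/\Q^{\rm cm})$, where $\Q^{\rm cm}$ is the union of the CM fields. This group is transitive on the embeddings of $F$ with a given restriction to $F_1$. The first assertion follows.

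For the second, recall Weil's theorem: if $x_\iota\in\epsilon+\Z$ is given for each embedding of a CM field, with $x_{\bar\iota}=-x_\iota$, then there is a unitary Hecke character with exponents $x_\iota$. If $F_1$ is CM, number the elements of $C_\iota$ for $\iota$ in a CM type of $F_1$, and compose the resulting characters with the norm from $F$. If $F_1$ is totally real, then $C_\iota=-C_\iota$. Number its positive elements, form the corresponding characters of $F_1(\sqrt{-1})$, compose with the norm from $F(\sqrt{-1})$ and induce to $F$. If the cardinality is odd, add the trivial character. \qed

\section{The case of interlaced representations}

\subsection{}
In this chapter $F$ is any number field. We consider regular sums of opposite classes and of degrees $N+1$ and $N\geq1$, of the form
\begin{equation}\label{shape}
\Pi=\Theta[1/2]\boxplus\Pi^0,\qquad \Sigma=\Theta'[1/2]\boxplus\Sigma^0,
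\end{equation}
where $\Pi^0$, $\Sigma^0$ are unitary and $\Theta$, $\Theta'$ are sums, possibly empty, of elementary representations.

\begin{definition}\label{inter}
The pair $(\Pi,\Sigma)$ is \emph{interlaced} if the following conditions hold.

\emph{(a)} At each $\iota$, the characters $z^{x_i}\bar z^{y_i}$ of $\Pi$ and $z^{x'_j}\bar z^{y'_j}$ of $\tilde\Sigma$ can be numbered so that
$$
x_1>x'_1>x_2>\dots>x'_N>x_{N+1},\qquad y_1<y'_1<y_2<\dots<y'_N<y_{N+1}.
$$

\emph{(b)} There is a finite prime $v$, unramified for $\Pi$ and $\Sigma$, such that $t_v(\tilde\Sigma)$ contains none of the multisets $q_v^{\pm1/2}t_v(\pi_i)$, where $\pi_i$ runs over the summands of $\Pi$.
\end{definition}

By \eqref{gal}, the conjugates of an interlaced pair are interlaced, with the same $v$. By (b) and \S\ref{RS}, no factor $L(s,\pi_i\times\rho_j)$ of $L(s,\Pi\times\Sigma)$ has a pole at $1/2$. Our aim is to express the condition $L(1/2,\Pi\times\Sigma)\ne0$ in topological terms.

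We fix an interlaced pair and the prime $v$. Replacing $(\Pi,\Sigma)$ by $(\Pi[1/2],\Sigma[-1/2])$ affects neither (a), (b) nor the $L$-function. Allowing this twist in \eqref{shape}, we assume that the exponents of $\Pi$ lie in $\frac N2+\Z$ and those of $\Sigma$ in $\frac{N-1}2+\Z$.

Let $G=\GL(N+1)$ and let $H=\GL(N)$ be its upper left block. Let $C_\infty$, $C'_\infty$ be the standard maximal connected compact subgroups of $G(F_\infty)$, $H(F_\infty)$. For neat compact open subgroups $K\subset G(\A_f)$ and $K'\subset K\cap H(\A_f)$ there is a natural map
$$
j:S'_{K'}=H(F)\ba H(\A)/C'_\infty K'\longrightarrow S_K=G(F)\ba G(\A)/\R_+^\times C_\infty K .
$$
For a real prime $w$ put $b_w=\lfloor (N+1)^2/4\rfloor$ and $b'_w=\lfloor N^2/4\rfloor$; for a complex one, $b_w=N(N+1)/2$ and $b'_w=N(N-1)/2$. With $b=\sum b_w$ and $b'=\sum b'_w$, the manifold $S'_{K'}$ has dimension $b+b'$. We orient it by an invariant orientation of $H(F_\infty)/C'_\infty$.

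Let $V$, $V'$ be the irreducible algebraic representations of $G(F\otimes\C)$, $H(F\otimes\C)$ having the infinitesimal characters of $\tilde\Pi$, $\tilde\Sigma$. The same letters denote their local systems. By (a) and the branching law, there is a non-zero $H$-invariant form $\beta=\bigotimes_{w|\infty}\beta_w$ on $V\otimes V'$.

\subsection{}\label{eis}
Let $I(\Pi)$ be the representation of $G(\A)$ induced from the summands of $\Pi$, those coming from $\Theta$ being placed first. The inducing point lies in the closed positive chamber, and its coordinates $s_i$ differ by $0$ or $1/2$. In this chamber the cuspidal Eisenstein series of $G$ can be singular only along the hyperplanes $s_i-s_j=1$ \cite{MW1}. They therefore define an intertwining map $E$ from $I(\Pi)$ to the space of automorphic forms. The same applies to $\Sigma$.

A subscript $\Pi$ on a cohomology space denotes the generalised eigenspace, with eigenvalues given by $\Pi$, for the Hecke operators outside a finite set of primes. This set contains $v$ and the primes where the levels, $\Pi$ or $\Sigma$ are ramified. A closed differential form is \emph{Eisenstein} if its coefficients lie in $E(I(\Pi))$, or in $E(I(\Sigma))$ in the case of $H$.

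\begin{lemma}\label{franke}
Every class in $H^\bullet(S_K,V)_\Pi$ or in $H^\bullet(S'_{K'},V')_\Sigma$ is represented by an Eisenstein form.
\end{lemma}

By Franke's theorem \cite[Theorem 18]{Fr}, $H^\bullet(S_K,V)$ is the relative Lie algebra cohomology of the space of automorphic forms. This space is a direct sum over cuspidal supports. The summand of a given support is spanned by the Taylor coefficients of the corresponding Eisenstein series, cleared of their poles, at the point of the closed positive chamber \cite[\S\S1.3--1.4]{FS}. By \S\ref{RS}, only the support $\pi_M=\bigotimes\pi_i$ contributes to our eigenspace, and there are no poles to clear.

The $\pi_i$ are pairwise distinct, by regularity. So the inducing section is the only term of type $\pi_M$ in the constant term, and the summand is isomorphic to $\ind(\pi_M\otimes\C[\mathfrak a])$. Here $\mathfrak a=\mathfrak a_M^G$ acts on polynomials by derivations. By Shapiro's lemma and Kostant's theorem \cite[III.3]{BW}, for a locally nilpotent $\mathfrak a$-module $B$ the cohomology of $\ind(\pi_M\otimes B)\otimes V$ is the tensor product of a fixed graded space with $H^\bullet(\mathfrak a,B)$, functorially in $B$. The map $H^\bullet(\mathfrak a,\C)\to H^\bullet(\mathfrak a,\C[\mathfrak a])=\C$ is surjective, which proves the lemma for $G$. Since $S'_{K'}$ is homotopy equivalent to its quotient by $\R_+^\times$, the proof for $H$ is the same. \qed

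\vspace{2mm}

Fix an additive character $\psi$ of $F\ba\A$ unramified at $v$; we use $\psi$ for $G$ and $\psi^{-1}$ for $H$. For $f=\bigotimes f_w$, the Whittaker coefficient of $E(f)$ is a product of local Jacquet integrals, divided by $\prod_{i<j}L^S(1,\pi_i\times\tilde\pi_j)$ \cite{Sh1}. This last product is finite and non-zero by \S\ref{RS}. We may therefore normalise the local Whittaker maps so that the coefficient is $\prod_w W_{f_w}$.

The unitary summands induce an irreducible generic unitary representation at each prime $w$. Its Langlands exponents are less than $1/2$, while $\Theta_w$ is tempered. So $I(\Pi)_w$ is a standard module, and so is $I(\Sigma)_w$. For standard modules the local Rankin--Selberg integrals, divided by $L_w(s,\Pi\times\Sigma)$, are entire and have no common zero \cite{JPSS,Ja}. Their values at $s=1/2$ thus define a \emph{non-zero} $H(F_w)$-invariant form $Z_w$ on $I(\Pi)_w\otimes I(\Sigma)_w$. The form $Z_v$ is non-zero on the unramified vectors.

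\subsection{}
The Archimedean input is the following. It is a case of the theorem of Jin, Liu and Sun \cite{JLS}; we include a deduction from the tempered case, which is Sun's theorem \cite{Sun}.

\begin{lemma}\label{arch}
For $w|\infty$, the form $Z_w\otimes\beta_w$ induces a non-zero pairing
$$
H^{b_w}(\mathfrak g_w,\R_+^\times C_w;I(\Pi)_w\otimes V_w)\times H^{b'_w}(\mathfrak h_w,\R_+^\times C'_w;I(\Sigma)_w\otimes V'_w)\to H^{b_w+b'_w}(\mathfrak h_w,C'_w;\C).
$$
\end{lemma}

Put $\mathfrak l=\mathfrak g_w\times\mathfrak h_w$ (complexified), with $\mathfrak h=\mathfrak h_w$ embedded diagonally. Put $I=I(\Pi)_w\hat\otimes I(\Sigma)_w$ and $\mathcal V=V_w\otimes V'_w$. By (a), the $x_i$ decrease while the $y_i$ increase, as they do for a tempered representation with the infinitesimal character of the trivial one; the same holds for $\Sigma$. Translation between regular infinitesimal characters preserves irreducibility and acts on induced representations by translating their parameters \cite[Ch.~7]{Vo2}. Hence $I$ is irreducible, and is the primary component of $I_0\otimes\mathcal V^*$ for the infinitesimal character of $\mathcal V^*$, where $I_0$ is irreducible, tempered and has cohomology with trivial coefficients. The projection onto $I$ is given by an element $z$ of the centre $\mathcal Z(\mathfrak l)$ of $U(\mathfrak l)$, and $z$ acts by $1$ on $\mathcal V^*$.

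Sun's theorem states that the Rankin--Selberg form $\lambda_0$ on $I_0$ induces a non-zero pairing in the degrees considered. Choose an $\mathfrak h$-invariant vector $\beta^*\in\mathcal V$ with $\beta_w(\beta^*)=1$. Let $\lambda$ be the restriction of $\lambda_0\otimes\beta^*$ to $I$. For dual bases $(v_k)$, $(v_k^*)$ of $\mathcal V$, $\mathcal V^*$, consider the equivariant map
$$
i:I_0\to I\otimes\mathcal V,\qquad i(x)=\sum_k z(x\otimes v_k^*)\otimes v_k .
$$
If $\sum z'\otimes z''$ is the coproduct of $z$, then $(\lambda\otimes\beta_w)(i(x))=\lambda_0(ux)$ with
$$
u=\sum\langle z''\beta_w,\beta^*\rangle z'\in U(\mathfrak l)^{\mathfrak h}.
$$
We have $U(\mathfrak l)=U(\mathfrak g_w)\oplus\mathfrak hU(\mathfrak l)$, and the centraliser of $\mathfrak{gl}_N$ in $U(\mathfrak{gl}_{N+1})$ is generated by the two centres \cite{Kn}. Hence $u\in\mathcal Z(\mathfrak l)+\mathfrak hU(\mathfrak l)$. As $\mathcal Z(\mathfrak l)$ acts on $I_0$ by the augmentation $\varepsilon$, we get $\lambda_0(ux)=\varepsilon(u)\lambda_0(x)$; and $\varepsilon(u)=\langle z\beta_w,\beta^*\rangle=1$.

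Thus $(\lambda\otimes\beta_w)\circ i=\lambda_0$, and $\lambda\otimes\beta_w$ induces a non-zero pairing. The space of $H(F_w)$-invariant forms on $I$ has dimension at most one \cite{SZ}, so $\lambda$ is a multiple of $Z_w$. \qed

\subsection{}\label{hecke}
Write $F_v^{N+1}=F_v^N\oplus F_ve$. A proper non-zero subspace of $F_v^{N+1}$ is \emph{special} if it is contained in $F_v^N$ or contains $e$. Let $P=MU$ be a proper standard parabolic subgroup of $G$, the stabiliser of a flag $\mathcal F$. We denote by $C_P$ the set of $g\in G(F_v)$ such that all the members of $g^{-1}\mathcal F$ are special. It is closed, and invariant by $P(F_v)$ on the left and by $H(F_v)$ on the right.

The multisets of $N$ elements of $\C^\times$ which contain one of the $q_v^{\pm1/2}t_v(\pi_i)$ form a Zariski closed set. By (b), it does not contain $t_v(\tilde\Sigma)$. Hence there is an element $T$ of the unramified Hecke algebra of $H(F_v)$ whose Satake transform $\hat T$ vanishes on this set and satisfies
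\begin{equation}\label{Tone}
\hat T\big(t_v(\tilde\Sigma)\big)=1 .
\end{equation}

A smooth representation $\Mm$ of $M(F_v)$ is \emph{of type $\Pi$} if, for each block $\GL(k)$ of $M$, the unramified Hecke algebra of $\GL(k,F_v)$ acts locally finitely on $\Mm^{\GL(k,\Oo_v)}$, and its eigenvalues there are Hecke matrices of partial sums of $\Pi$.

\begin{lemma}\label{kill}
Let $\Mm$ be of type $\Pi$, and let $\Phi\in\ind_{P(F_v)}^{G(F_v)}\Mm$ be fixed by $H(\Oo_v)$. Then $T^m\Phi$ vanishes on $C_P$ for large $m$.
\end{lemma}

Every flag of special subspaces is $H(F_v)$-conjugate to a flag of coordinate subspaces stable under the upper triangular subgroup of $H$. So $C_P$ is a finite union of sets $P(F_v)\sigma H(F_v)$, where $\sigma$ is a permutation matrix and $P'=\sigma^{-1}P\sigma$ meets $H$ in a standard parabolic subgroup $Q$, possibly $H$ itself. Since $P'\neq G$, it has a block $\GL(k)$ which does not involve $e$. This is also a block of $Q$, and on it $\delta_{P'}^{1/2}\delta_Q^{-1/2}=|\det|^{\pm1/2}$.

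The function $h\mapsto\Phi(\sigma h)$ is an unramified vector of $\ind_Q^H(\Mm\otimes\delta_{P'}^{1/2}\delta_Q^{-1/2})$. It is determined by $\Phi(\sigma)$, on which $T$ acts by $\hat T$, viewed in the unramified Hecke algebra $\Hh_k\otimes\Hh'$ of the Levi subgroup of $Q$. Here $\Hh_k$ is the algebra of the chosen block. The vector $\Phi(\sigma)$ is annihilated by a product of maximal ideals $\mathfrak n$ of $\Hh_k$, each attached to a multiset containing some $q_v^{\pm1/2}t_v(\pi_i)$. For each of them $\hat T\in\mathfrak n\otimes\Hh'$. So a power of $\hat T$ annihilates $\Phi(\sigma)$. \qed

\vspace{2mm}

An automorphic form $\phi$ on $G$ is \emph{depleted} if, for each maximal standard $P$, the constant term $\phi_P(g)$ vanishes whenever $g_v\in C_P$. As $\phi$ runs over $E(I(\Pi))$, the functions $(m,g^v)\mapsto\delta_P(m)^{-1/2}\phi_P(mg^v)$ on $M(F_v)\times G(\A^v)$ form a representation of $M(F_v)$. It is of type $\Pi$, because the cuspidal supports of $\phi_P$ are obtained by distributing the $\pi_i$ among the blocks of $M$. Lemma~\ref{kill} therefore gives:
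\begin{equation}\label{depl}
\textit{if $\phi\in E(I(\Pi))$ is fixed by $H(\Oo_v)$, then $T^m\phi$ is depleted for large $m$.}
\end{equation}

\subsection{}
The operator $T$ has a parallel effect in topology. Take $K=K_vK^v$, with $K^v$ fixed and so small that $K$ is neat for every $K_v$. The Borel--Serre compactification $\bar S_K$ \cite{BS} is a compact manifold with corners. Its boundary is the union, over the proper standard $P$, of the closed faces
$$
\partial_P=P(F)\ba\big(\overline{e(P)}\times G(\A_f)/K\big),
$$
and $\partial_P\cap\partial_{P'}=\partial_{P\cap P'}$. For $P$ maximal, let $D_P$ be the open and closed subset of $\partial_P$ defined by $g_v\in C_PK_v$. Let $D_K$ be the union of the $D_P$. Passing to the limit over $K_v$, put
$$
\Hh^\bullet=\varinjlim H^\bullet(S_K,V)_\Pi,\quad \Hh_D^\bullet=\varinjlim H^\bullet(D_K,V)_\Pi,\quad \Hh^\bullet_{\rel}=\varinjlim H^\bullet(\bar S_K,D_K;V)_\Pi .
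$$
The subscripts make sense because $D_K$ is defined by a condition at $v$ alone, so that the Hecke correspondences away from $v$ act. The three spaces are smooth $H(F_v)$-modules, and there is an exact sequence
\begin{equation}\label{exact}
\Hh_D^{b-1}\longrightarrow\Hh^b_{\rel}\longrightarrow\Hh^b .
\end{equation}

\begin{lemma}\label{nilp}
Every $H(\Oo_v)$-fixed vector of $\Hh^\bullet_D$ is annihilated by a power of $T$.
\end{lemma}

By the Mayer--Vietoris spectral sequence, it is enough to prove the same for each intersection $D_{P_1}\cap\dots\cap D_{P_k}$. This is the part of $\partial_P$, $P=\bigcap P_i$, where $g_v$ lies in $\bigcap(C_{P_i}K_v)$. As $K_v$ shrinks, these sets form a fundamental system of neighbourhoods of $C_P$ modulo $P(F_v)$.

The cohomology of $\partial_P$ is parabolically induced from the cohomology of the locally symmetric spaces of $M$ with coefficients in $H^\bullet(\mathfrak u,V)$; see \cite[Ch.~4]{HR}. Thus
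$$
\varinjlim H^\bullet(\partial_P,V)_\Pi=\ind_{P(F_v)}^{G(F_v)}\Mm
$$
for an admissible representation $\Mm$ of $M(F_v)$. Apply Franke's theorem to $M$, and decompose according to cuspidal supports. By \S\ref{RS}, the supports which contribute to the eigenspace of $\Pi$ consist of the $\pi_i$. Hence $\Mm$ is of type $\Pi$. The limit of the cohomology of our intersection is the space of restrictions to $C_P$ of the elements of $\ind\,\Mm$. A fixed vector lifts to a fixed vector, and Lemma~\ref{kill} applies. \qed

\subsection{}
We now compare the analytic and the topological constructions. Let $t$ be the product of defining functions of the hypersurfaces $\partial_P$, and $t_D$ the product of defining functions of the $D_P$, for $P$ maximal.

Let $h$ run over a Siegel set of $H(\A)$, the central direction included, and let $(a_1,\dots,a_N)\in(\R_+^\times)^N$ be its split component. Insert $1$ after the last $a_i\geq1$, or at the beginning if there is none. We see that $h$ lies in a Siegel set of $G$ for the Borel subgroup attached to an ordered basis $(e_1,\dots,e_i,e,e_{i+1},\dots,e_N)$. All the members of this flag are special, and $h_v\in H(F_v)$. So the only boundary hypersurfaces approached by $j(h)$ are contained in $D_K$. Moreover each $a_k^{\pm1}$ is a product of values of simple roots. It follows that, for some $\delta>0$,
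\begin{equation}\label{proper}
t_D(j(h))\asymp t(j(h))\ll\|h\|^{-\delta}.
\end{equation}

In particular $j:S'_{K'}\to\bar S_K\smallsetminus D_K$ is proper, and it induces a map $j^*$ from $H^\bullet(\bar S_K,D_K;V)$ to $H^\bullet_c(S'_{K'},V)$. Choose a Haar measure on $H(\A_f)$ giving rational volumes to compact open subgroups. For $c\in\Hh^b_\rel$ and $c'\in\varinjlim H^{b'}(S'_{K'},V')_\Sigma$, the limit being again over the level at $v$, put
$$
B(c,c')=\mathrm{vol}(K')\int_{S'_{K'}}\beta(j^*c\cup c')\qquad(K'\text{ small}).
$$
This pairing is $H(F_v)$-invariant.

\begin{lemma}\label{derham}
Let $\omega$ be an Eisenstein form of degree $b$ on $S_K$ with depleted coefficients. It defines a class $[\omega]_\rel\in\Hh^b_\rel$ lifting $[\omega]$, compatibly with the action of $H(F_v)$. For every Eisenstein form $\omega'$ of degree $b'$ on $S'_{K'}$,
$$
B([\omega]_\rel,[\omega'])=\mathrm{vol}(K')\int_{S'_{K'}}\beta(j^*\omega\wedge\omega'),
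$$
and the integral converges absolutely.
\end{lemma}

Consider the complex $\Omega^\bullet$ of sheaves on $\bar S_K$ whose sections are the smooth $V$-valued forms on the interior with the following property. Locally, in the charts of $\bar S_K$, every derivative of every coefficient is $O(t^{-A}t_D^{A'})$ for some $A$ and all $A'$. These sheaves are fine. Near a point outside $D_K$, the homotopy operator of the linear contraction of a chart to an interior point preserves the estimates. So the cohomology of the stalk is $V$, in degree $0$. Near a point of $D_K$, let $t_1$ be a coordinate defining a hypersurface contained in $D_K$. Integration from $t_1=0$ preserves the estimates and is a contracting homotopy. Hence $\Omega^\bullet$ resolves the extension by zero of $V|_{\bar S_K\smallsetminus D_K}$, and computes $H^\bullet(\bar S_K,D_K;V)$. So does its subcomplex of forms which are smooth on $\bar S_K$ and vanish near $D_K$.

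On a Siegel set the boundary coordinates are the $a^{-\alpha}$, for $\alpha$ a simple root. The coordinate vector fields and the invariant ones are combinations of each other, with coefficients all of whose derivatives are bounded by powers of $t^{-1}$. If $P$ is the maximal parabolic subgroup attached to $\alpha$, an automorphic form $\phi$ satisfies $\phi-\phi_P=O(t^{-A}a^{-A'\alpha})$ for some $A$ and all $A'$ \cite[I.2.10]{MW2}. The derivatives of a depleted form are depleted. Hence $\omega$ is a global section of $\Omega^b$; where several hypersurfaces of $D_K$ meet, take the geometric mean of the estimates. This defines $[\omega]_\rel$. The construction commutes with changes of level, with $H(F_v)$ and with the Hecke operators away from $v$. In particular the class lies in the eigenspace of $\Pi$.

Write $\omega=\omega_0+d\eta$, where $\omega_0$ vanishes near $D_K$ and $\eta$ is a section of $\Omega^{b-1}$. By \eqref{proper}, $j^*\omega$, $j^*\eta$ and $j^*d\eta$ decrease rapidly, while $\omega'$ has moderate growth. Stokes's formula gives the last assertion. \qed

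\begin{lemma}\label{unfold}
Let $f=\bigotimes f_w\in I(\Pi)$ and $f'=\bigotimes f'_w\in I(\Sigma)$, and assume $E(f)$ depleted. For suitable Haar measures,
$$
\int_{[H]}E(f)(h)\,E(f')(h)\,dh=L(1/2,\Pi\times\Sigma)\prod_wZ_w(f_w,f'_w).
$$
\end{lemma}

By the estimates just used, $\phi=E(f)$ decreases rapidly on $[H]$, the central direction included. So the integral, with a factor $|\det h|^{s-1/2}$ inserted, is an entire function of $s$. The mirabolic subgroup of $G$ stabilises $F_v^N$, so its $F_v$-points lie in every $C_P$. Hence the restriction of $\phi$ to the ad\`elic mirabolic subgroup is cuspidal. This is all that is required for the expansion of Piatetski-Shapiro and Shalika,
$$
\phi(h)=\sum_{\gamma\in U_H(F)\ba H(F)}W_\phi(\gamma h),
$$
where $U_H$ is the upper unipotent subgroup of $H$. For large $\Re(s)$ the integral now unfolds as for a cusp form; absolute convergence follows from the usual gauge estimates for $W_\phi$ and the moderate growth of $E(f')$. By \S\ref{eis} the result is the product of the local Rankin--Selberg integrals. Continue analytically to $s=1/2$. \qed

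\subsection{}
We can now give the topological criterion.

\begin{proposition}\label{crit}
The number $L(1/2,\Pi\times\Sigma)$ is non-zero if and only if, for some levels, there are $H(\Oo_v)$-fixed classes $c$, $c'$ with $B(c,c')\ne0$.
\end{proposition}

Assume $L(1/2,\Pi\times\Sigma)\neq0$. At the Archimedean primes choose cocycles with a non-zero pairing (Lemma~\ref{arch}). At the finite primes choose vectors with $Z_w(f_w,f'_w)\ne0$, unramified at $v$ and almost everywhere. We obtain Eisenstein forms $\omega$, $\omega'$. By \eqref{depl}, $T^m\omega$ has depleted coefficients for large $m$. The invariance of $Z_v$ and \eqref{Tone} give $Z_v(T^mf_v,f'_v)=Z_v(f_v,f'_v)$. By Lemmas~\ref{derham} and~\ref{unfold}, $B([T^m\omega]_\rel,[\omega'])\ne0$.

Conversely, assume $L(1/2,\Pi\times\Sigma)=0$, and let $c$, $c'$ be fixed by $H(\Oo_v)$. By Lemma~\ref{franke}, the image of $c$ in $\Hh^b$ and the class $c'$ are represented by Eisenstein forms $\omega$, $\omega'$. By averaging, we may take these fixed by $H(\Oo_v)$. Then \eqref{Tone} gives $B(Tx,c')=B(x,c')$ for every fixed vector $x$. For large $m$, the class $T^mc-[T^m\omega]_\rel$ is defined and has image $0$ in $\Hh^b$. By \eqref{exact} and Lemma~\ref{nilp} a power of $T$ annihilates it, so it is orthogonal to $c'$. Therefore
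$$
B(c,c')=B(T^mc,c')=B([T^m\omega]_\rel,[\omega']),
$$
and this vanishes by Lemmas~\ref{derham} and~\ref{unfold}. \qed

\vspace{2mm}

Let $a\in\Aut(\C)$. By \eqref{gal}, the representations $V\otimes_{\C,a}\C$ of $G(F)$ and $V'\otimes_{\C,a}\C$ of $H(F)$ are the coefficient systems of $({}^a\Pi,{}^a\Sigma)$. The spaces $\bar S_K$, $D_K$, $S'_{K'}$ are the same for both pairs. Change of scalars gives $a$-linear bijections between the cohomology groups. They commute with Hecke correspondences, with $H(F_v)$, with $j^*$, with cup-products and with integration. They carry the eigenspaces of $\Pi$, $\Sigma$ to those of ${}^a\Pi$, ${}^a\Sigma$, by \eqref{gal} and our normalisation of the classes. So the criterion of Proposition~\ref{crit} holds for both pairs or for neither, and we have proved:

\begin{theorem}\label{thinter}
If $(\Pi,\Sigma)$ is interlaced then, for all $a\in\Aut(\C)$,
$$
L(1/2,\Pi\times\Sigma)=0\iff L(1/2,{}^a\Pi\times{}^a\Sigma)=0 .
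$$
\end{theorem}

\subsection{}
The non-unitary summands in \eqref{shape} allow us to weaken the interlacing condition considerably.

\begin{definition}\label{defsep}
Let $\Pi^0$, $\Sigma^0$ be regular unitary sums, of classes $\frac12$ and $0$ and of any degrees. Put $A_\iota=\Ex_\iota(\Pi^0)$ and $B_\iota=\Ex_\iota(\tilde\Sigma^0)$. The pair is \emph{separated} if

\emph{(i)} for every $\iota$, whenever $x-\frac12$ and $x+\frac12$ both lie in one of the sets $A_\iota$, $B_\iota$, the number $x$ lies in the other;

\emph{(ii)} the degree of $\Sigma^0$ is odd, or $F_1$ is a CM field.
\end{definition}

\begin{theorem}\label{sep}
Let $F$ be any number field and $(\Pi^0,\Sigma^0)$ a separated pair. For all $a\in\Aut(\C)$,
$$
L(1/2,\Pi^0\times\Sigma^0)=0\iff L(1/2,{}^a\Pi^0\times{}^a\Sigma^0)=0 .
$$
\end{theorem}

We construct finite sets $Y_\iota\subset\Z$ and $Y'_\iota\subset\frac12+\Z$. By (i), two neighbours in $A_\iota\cup B_\iota$ which belong to the same set differ by at least $2$. If they lie in $B_\iota$, put into $Y_\iota$ an integer strictly between them. If they lie in $A_\iota$, put into $Y'_\iota$ an element of $\frac12+\Z$ strictly between them. The sets $A_\iota\cup Y_\iota$ and $B_\iota\cup Y'_\iota$ now alternate. Continue the alternation beyond the two ends, by steps of length at least $2$, until it begins and ends in $A_\iota\cup Y_\iota$ and has $2N+1$ terms, with $N$ independent of $\iota$.

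The families $(Y_\iota)$, $(Y'_\iota)$ can be made admissible. If $F_1$ is CM, make the choices over a CM type and take their opposites over the conjugate type. If $F_1$ is totally real, then $0\in B_\iota$ by (ii); make the choices on the positive half-line and reflect them. By Lemma~\ref{adm} there are sums $\Theta$, $\Theta'$ of elementary representations with $\Ex_\iota(\Theta)=Y_\iota$ and $\Ex_\iota(\tilde\Theta')=Y'_\iota$. Define $\Pi$, $\Sigma$ by \eqref{shape}.

A term $c$ of the alternating sequence corresponds to a character $z^x\bar z^y$ of $\Pi$ or $\tilde\Sigma$, where $(x,-y)$ is equal to
$$
(c,c)\ \ (c\in A_\iota\cup B_\iota),\qquad(c+\tfrac12,c-\tfrac12)\ \ (c\in Y_\iota),\qquad(c-\tfrac12,c+\tfrac12)\ \ (c\in Y'_\iota).
$$
A new term is at distance at least $1$ from the old ones and at least $2$ from the other new ones. So both $x$ and $-y$ increase strictly with $c$. This is condition (a).

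For (b), fix a finite prime $v$ where all the data are unramified. The characters of finite order unramified at $v$ take infinitely many values on a uniformiser. Twisting $\Theta'$ by such a character, we arrange that no eigenvalue of $t_v(\tilde\Theta'[-1/2])$ occurs in $q_v^{\pm1/2}t_v(\Pi^0)$. Twisting $\Theta$, we then arrange that no eigenvalue of $q_v^{\pm1/2}t_v(\Theta[1/2])$ occurs in $t_v(\tilde\Sigma)$. It remains to exclude $q_v^{\pm1/2}t_v(\pi_i)\subset t_v(\tilde\Sigma^0)$ for a summand $\pi_i$ of $\Pi^0$. Since $|\det t_v(\pi_i)|=1$, such an inclusion would contradict \eqref{JSbound}.

Thus $(\Pi,\Sigma)$ is interlaced. We have
$$
L(\tfrac12,\Pi\times\Sigma)=L(\tfrac12,\Pi^0\times\Sigma^0)\,L(1,\Theta\times\Sigma^0)\,L(1,\Pi^0\times\Theta')\,L(\tfrac32,\Theta\times\Theta').
$$
The last three factors are finite by (b) and non-zero by \S\ref{RS}. The same holds after conjugation by $a$, and Theorem~\ref{thinter} concludes the proof. \qed

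\section{Non-vanishing of central values}

\subsection{}
For integers $k\ge0$ and $R\ge1$, put $\Lambda(k,R)=\{iR:\ i\in\Z,\ |i|\le k\}$.

\begin{theorem}\label{nvreal}
Let $F$ be totally real, $\Sigma$ a unitary sum, $\Tt$ a finite set of finite primes and $d\geq1$. There are an integer $k$ and a Hecke character $\chi$ of finite order such that, for every large $R$, some unitary sum $\tau$ has the following properties:

\emph{(i)} $\Ex_\iota(\tau)=\Lambda(k,R)$ for every $\iota$;

\emph{(ii)} for $w\in\Tt$, $\tau$ is unramified at $w$ and $t_w(\tau)^d$ has distinct eigenvalues;

\emph{(iii)} $L^S(1/2,\tau\times(\chi\otimes\Sigma))\ne0$ for all large finite sets $S$.
\end{theorem}

Condition (ii) will serve only in \S\ref{solv}. The proof occupies \S\S\ref{integral}--\ref{poincare}, where the letters $G$, $N$, $U$ change their meaning.

Let $\varrho_1,\dots,\varrho_h$ be the distinct summands of $\chi\otimes\Sigma$. We take $\chi$ of large prime order. Considering central characters, we see that no $\varrho_i$ is then a twist of a $\tilde\varrho_j$ by a character of order at most $2$. Let $\varrho$ be the representation of $\GL(n,\A)$ induced from $\varrho_1\otimes\dots\otimes\varrho_h$, realised by Eisenstein series on the unitary axis. Its local components are irreducible, unitary and generic. We shall have $k=n+1$.

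\subsection{}\label{integral}
Let $G=\Sp(n+1)$ be the split symplectic group of rank $n+1$. Its Siegel parabolic subgroup $\GL(n+1)U$ stabilises the Lagrangian subspace with basis $e_1,\dots,e_{n+1}$, and $U$ is the group of symmetric matrices. Let $N_m\subset P_m$ be the upper unipotent and the mirabolic subgroups of $\GL(m)$. The character $\psi_U(u)=\psi(u_{n+1,n+1})$ is fixed by $P_{n+1}$. Together with the standard character of $N_{n+1}$, it defines a generic character $\psi_N$ of $N=N_{n+1}U$.

Let $J$ be the stabiliser of $e_{n+1}$. It is the semidirect product of $\Sp(n)$ and a Heisenberg group, and contains $\GL(n)U$. Let $X\cong F^n$ be the intersection of the Heisenberg group with $\GL(n+1)$. The Weil representation $\omega$ of the double cover of $J(\A)$, with central character $\psi^{-1}$, acts on the Schwartz functions $\varphi$ on $X(\A)$. For $x\in X$, $u\in U$ and $m$ in the cover of $\GL(n)$,
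$$
\omega(x)\varphi(0)=\varphi(x),\qquad\omega(um)\varphi(0)=\psi_U^{-1}(u)\,\gamma_\psi(m)\,|\det m|^{1/2}\varphi(0),
$$
where $\gamma_\psi$ is a genuine character. Let $f_s$ be a standard section of the representation of the metaplectic cover of $\Sp(n,\A)$ induced from $\gamma_\psi^{-1}\varrho[s]$. Then
$$
\Xi_s(g)=\omega(g)\varphi(0)\,f_s(g)
$$
is a $\varrho$-valued function on $J(\A)$. The functions $\Xi_0$ span a dense subspace of the unitarily induced representation
$$
\xi=\bigotimes_w\xi_w=\ind_{\GL(n)U}^J(\varrho\otimes\psi_U^{-1}).
$$

For large $\Re(s)$ put $\Ee_s(g)=\sum_\gamma\Xi_s(\gamma g)(1)$, the sum being over $(\GL(n)U)(F)\ba J(F)$. This is the product of the theta series of $\varphi$ and the Eisenstein series of $f_s$. It is holomorphic at the point $s=0$, which lies on the unitary axis \cite[IV.1.11]{MW2}. We need two remarks.

First, the $(U,\psi_U^{-1})$-coefficient of $\Ee_0$ is the product of $\omega(g)\varphi(0)$ and the Siegel constant term of the Eisenstein series. By the choice of $\chi$, the section $f_0$ is the only part of this constant term with cuspidal support $(\varrho_1,\dots,\varrho_h)$. So
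\begin{equation}\label{recover}
\textit{$\Xi_0$ is recovered from $\Ee_0$ by operations commuting with right convolution.}
\end{equation}

Secondly, let $g$ lie in a Siegel set of $J(\A)$, with split component $a\in\GL(n)$. The vector $g^{-1}(e_1\wedge\dots\wedge e_{n+1})$ has height $\asymp|\det a|^{-1}$, whereas the heights of non-zero rational vectors are bounded below. So $|\det a|$, and with it $\|g\|$, is bounded by a fixed power of $\|\gamma g\|$, uniformly in $\gamma\in G(F)$. Hence the cusp forms of $G$ decrease rapidly on $[J]$, and
\begin{equation}\label{growth}
\Ee_0(g)\ll\|\gamma g\|^{A_0}\qquad(g\in J(\A),\ \gamma\in G(F)),
\end{equation}
where $A_0$ depends only on $\varrho$.

\begin{lemma}\label{period}
Let $\phi$ be a smooth vector in a cuspidal representation $\sigma$ of $G(\A)$, and suppose $\int_{[J]}\phi\,\Ee_0\ne0$. Then $\sigma$ is globally generic. If moreover $\sigma$ is tempered everywhere, then $L^S(s,\sigma\times\varrho)$ does not vanish at $s=1/2$, for all large $S$.
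\end{lemma}

This is the integral of \cite{GRS}; we recall the computation because $\varrho$ is not cuspidal. We may assume the data factorisable. Let $\phi^U$ be the $(U,\psi_U)$-coefficient of $\phi$. The character $\psi_U$ is trivial on the intersection of $U$ with the unipotent radical of the stabiliser of $\langle e_1,\dots,e_i\rangle$, for $i\le n$. So $\phi^U$ is cuspidal on $P_{n+1}$, and $\phi^U(g)=\sum W_\phi(\gamma g)$, the sum being over $N_n(F)\ba\GL(n,F)$. For large $\Re(s)$ we obtain
$$
\int_{[J]}\phi\,\Ee_s=\int_{\GL(n,F)U(\A)\ba J(\A)}\phi^U(g)\,\Xi_s(g)(1)\,dg=\int_{(N_nU)(\A)\ba J(\A)}W_\phi(g)W_{\Xi_s}(g)\,dg ,
$$
where $W_{\Xi_s}(g)$ is the $\psi^{-1}$-Whittaker coefficient of $\Xi_s(g)$ at $1$. In particular $W_\phi\ne0$, and the integral is an Euler product.

Locally write $g=ax\kappa$, with $a=\mathrm{diag}(a_1,\dots,a_n)\in\GL(n)$, $x\in X$, and $\kappa$ in the maximal compact subgroup of $\Sp(n)$. Let $\delta_G$, $\delta_n$ be the modulus characters of the Borel subgroups of $G$ and $\GL(n)$, so that $\delta_G(a)=\delta_n(a)|\det a|^{n+3}$. The measure is $\delta_n(a)^{-1}|\det a|^{-n-2}da\,dx\,d\kappa$, and the local integral is
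\begin{equation}\label{local}
\int\delta_G(a)^{-1/2}W_\phi(ax\kappa)\ \delta_n(a)^{-1/2}W_{f_0(\kappa)}(a)\ \omega(\kappa)\varphi(x)\ |\det a|^{s+1/2}\,da\,dx\,d\kappa .
\end{equation}
For unramified data, the formula of Casselman and Shalika \cite{CS} turns this into a sum over the partitions $\mu$ with at most $n$ parts, which Littlewood's identity evaluates:
$$
\sum_\mu\mathrm{ch}_\mu^{\SO(2n+3)}(t_w(\sigma))\,\mathrm{ch}_\mu^{\GL(n)}(t_w(\varrho))\,q_w^{-|\mu|(s+1/2)}=\frac{L_w(s+\frac12,\sigma\times\varrho)}{L_w(2s+1,\varrho,S^2)} .
$$

Now let $w$ be any prime, with $\sigma_w$ tempered. Put $a_{n+1}=1$ and $\nu(a)=\prod_{i\le n}(1+|a_i/a_{i+1}|)$. The standard estimates of Whittaker functions by their exponents (\cite{CS}, \cite[15.2]{Wa}) give, for all $\varepsilon>0$ and all $A$,
$$
\delta_G(a)^{-1/2}W_\phi(ax\kappa)\ll(1+\|x\|)^{A'}|\det a|^{-\varepsilon}\nu(a)^{-A},
$$
with $A'$ depending on $A$ and $\varepsilon$. Since $\varrho_w$ is unitary and generic, they also give
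$$
\delta_n(a)^{-1/2}W_{f_0(\kappa)}(a)\ll|\det a|^{-\vartheta}\nu(a)^{A''}
$$
for some $\vartheta<1/2$ and some $A''$. So \eqref{local} converges and is holomorphic for $\Re(s)>\vartheta-1/2$, and in particular at $s=0$. Finally $L^S(s,\varrho,S^2)$ has no zero at $s=1$ \cite{Sh1,Sh2}. A zero of $L^S(s,\sigma\times\varrho)$ at $1/2$ would therefore make the period vanish. \qed

\subsection{}
The next lemma is local. The groups are taken over a completion $F_w$, and induction is unitary.

\begin{lemma}\label{mackey}
Let $\Phi$ be a continuous function on $G$, either compactly supported or $O(\|g\|^{-A})$ with $A$ large in terms of $n$. Suppose that $\Phi$ acts non-trivially on $L^2(N\ba G,\psi_N^{-1})$. Then for some $x,y\in G$ the operator $\int_J\Phi(xgy)\,\xi_w(g)\,dg$ is non-zero.
\end{lemma}

The operators $\int_J\Phi(x^{-1}gy)\xi_w(g)\,dg$ form the kernel by which $\Phi$ acts on $\ind_J^G\xi_w$. It is therefore enough to show that this representation contains $\ind_N^G\psi_N^{-1}$. By induction in stages,
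$$
\ind_J^G\xi_w=\ind_{P_{n+1}U}^G\big((\ind_{\GL(n)}^{P_{n+1}}\varrho_w)\otimes\psi_U^{-1}\big).
$$
Write $P_{n+1}=\GL(n)Y$ with $Y\cong F_w^n$. The group $\GL(n)$ is transitive on the non-trivial characters of $Y$, with stabiliser $P_n$. So the Fourier transform on $Y$ gives
$$
\ind_{\GL(n)}^{P_{n+1}}\varrho_w\cong\ind_{P_nY}^{P_{n+1}}(\varrho_w|_{P_n}\otimes\psi^{-1}).
$$
The restriction to $P_n$ of a generic irreducible unitary representation contains $\ind_{N_n}^{P_n}\psi^{-1}$ \cite[I, \S\S1 and 3]{JS}. Inducing in stages once more, we get the assertion. \qed

\subsection{}\label{poincare}
We prove Theorem~\ref{nvreal}, starting from a function $\Phi^0=\bigotimes\Phi^0_w$ on $G(\A)$.

For $w$ real, let $\sigma_w^0$ be the $\psi_N$-generic discrete series representation with infinitesimal character $(R,2R,\dots,(n+1)R)$ \cite{Vo1}, and $\Phi^0_w$ a non-zero $K$-finite coefficient of $\sigma_w^0$. Given $A$, we have $\Phi^0_w(g)\ll\|g\|^{-A}$ as soon as $R$ is large enough \cite{Mi}. A generic discrete series representation embeds in the corresponding Whittaker $L^2$-space \cite[15.3]{Wa}. So the dual of $\sigma^0_w$ occurs in $L^2(N\ba G,\psi_N^{-1})$, on which $\Phi^0_w$ therefore acts non-trivially.

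For $w\in\Tt$, let $\Phi^0_w$ be the spherical function whose Satake transform at $t\in\SO(2n+3,\C)$ is the discriminant of the characteristic polynomial of $t^d$. It is non-zero on some irreducible unramified principal series, and such a representation is generic. Pairing its spherical Whittaker function with functions of compact support modulo $N$, we see that $\Phi^0_w$ too acts non-trivially on $L^2(N\ba G,\psi_N^{-1})$.

At the other primes, let $\Phi^0_w$ be the characteristic function of a compact open subgroup $K_w$ such that $\xi_w$ has a non-zero vector fixed by $K_w\cap J$. We take $K_w=G(\Oo_w)$ almost everywhere.

By Lemma~\ref{mackey} there is a translate $\Phi(g)=\Phi^0(xgy)$, with $y$ trivial outside $\Tt\cup\infty$, whose restriction to $J(\A)$ acts non-trivially on $\xi$, and hence on some $\Xi_0$. By \eqref{recover}, the function $g_0\mapsto\int_{J(\A)}\Phi(g)\Ee_0(g_0g)\,dg$ is not identically zero. Multiplying $x$ by an element of $J(\A)$, we may assume
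\begin{equation}\label{identity}
\int_{J(\A)}\Phi(g)\,\Ee_0(g)\,dg\ne0 .
\end{equation}

Fix a finite prime $u\notin\Tt$. Let $\Phi_m$ be the product of $\Phi$ and the characteristic function of the set of $g$ such that $g_ue_{n+1}\equiv e_{n+1}$ modulo $\mathfrak p_u^m\Oo_u^{2n+2}$. This set is invariant by $J(\A)$ on the right. Form the Poincar\'e series
$$
\mathcal P_m(g)=\sum_{\gamma\in G(F)}\Phi_m(\gamma g).
$$
If $A$ is large in terms of $A_0$ and $n$, the sum $\sum_\gamma|\Phi(\gamma g)|\,\|\gamma g\|^{A_0}$ is bounded. By \eqref{growth},
$$
\int_{[J]}\mathcal P_m\,\Ee_0=\sum_{\gamma\in G(F)/J(F)}\ \int_{J(\A)}\Phi_m(\gamma g)\,\Ee_0(g)\,dg
$$
is then a subseries of a fixed absolutely convergent series. Only the cosets with $\gamma e_{n+1}\equiv e_{n+1}$ modulo $\mathfrak p_u^m$ are retained. As $m\to\infty$ the sum tends to \eqref{identity}. We fix $m$ such that it is non-zero.

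Since the $\Phi^0_w$, for $w|\infty$, are integrable coefficients of discrete series, $\mathcal P_m$ is a right translate of a cusp form. It is a finite sum of vectors in cuspidal representations $\sigma$ with $\sigma_w\cong\sigma_w^0$ for $w|\infty$. For $w\in\Tt$, the form $g\mapsto\mathcal P_m(gy^{-1})$ lies in the image of the Hecke operator $\Phi^0_w$. So these $\sigma$ are unramified at $w$, and $t_w(\sigma)^d$ has distinct eigenvalues. One of them has a non-zero period against $\Ee_0$. By Lemma~\ref{period} it is globally generic.

By \cite[\S7]{CKPS}, this $\sigma$ transfers to a sum $\tau$ of self-dual unitary cuspidal representations, of degree $2n+3$, compatibly with the local transfer at every prime. Thus $\tau$ satisfies (i) and (ii). Each summand of $\tau$ is self-dual and regular. After base change to a suitable CM quadratic extension and a twist by a unitary character, it becomes cuspidal, conjugate self-dual and regular algebraic. It is therefore tempered at all finite primes \cite[Theorem 1.2]{Ca}. The Langlands exponents of the generic representation $\sigma_w$ are among those of its transfer \cite[\S\S7 and 10]{CKPS}, so $\sigma$ is tempered everywhere.

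Lemma~\ref{period} now gives $L^S(1/2,\tau\times\varrho)\neq0$. By \S\ref{RS} each $L^S(1/2,\tau\times\varrho_i)$ is non-zero, which proves (iii). \qed

\subsection{}\label{solv}
Base change extends the result to a larger class of fields.

\begin{theorem}\label{nvsolv}
Let $F$ be a solvable extension of a totally real field $F_0$, and $\Sigma$ a unitary sum over $F$. There is an integer $k$ such that, for every large $R$, some unitary sum $\tau$ over $F$ satisfies $\Ex_\iota(\tau)=\Lambda(k,R)$ for all $\iota$, and $L^S(1/2,\tau\times\Sigma)\ne0$ for all large $S$.
\end{theorem}

Along a tower $K'/K$ of cyclic extensions of prime degree, base change $\Pi\mapsto\Pi_{K'}$ and automorphic induction $AI$ carry unitary sums to unitary sums \cite{AC}. Base change preserves exponents, and
\begin{equation}\label{ai}
L^S(s,\Pi\times AI(\Sigma'))=L^S(s,\Pi_{K'}\times\Sigma').
\end{equation}
If $F/F_0$ is such a tower, apply Theorem~\ref{nvreal} to $AI(\Sigma)$. This gives $\chi$ and a sum $\tau_0$ over $F_0$, and we take $\tau=(\chi\otimes\tau_0)_F$.

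In general let $E$ be the Galois closure of $F/F_0$ and $\Gamma=\Gal(E/F)$. We use the theorem of Clozel and Rajan \cite[Theorem 3]{CR}: a $\Gamma$-invariant unitary cuspidal representation over $E$ becomes, after a twist by a $\Gamma$-invariant Hecke character $\eta$, the base change of a cuspidal representation over $F$.

We claim that $\eta$ can be taken in a fixed finite set $\Psi$ of characters of finite order. Let $C_E$ be the id\`ele class group, $C_E^\circ$ its identity component, and $\mathcal N$ the kernel of the norm to $F$, a compact group. The group $\hat H^{-1}(\Gamma,C_E)$ is finite, and $\hat H^{-1}(\Gamma,C_E^\circ)=0$ \cite[VIII, \S\S1--2]{NSW}. So there are finitely many possibilities for $\eta|_{\mathcal N}$, and each is trivial on $\mathcal N\cap C_E^\circ$. Each therefore extends to a character $\eta'$ of $C_E/C_E^\circ$, which has finite order. The quotient $\eta/\eta'$ is trivial on $\mathcal N$, hence is a base change from $F$. This proves the claim.

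Choose a tower $F_0=K_0\subset\dots\subset K_l=E$ of cyclic extensions of prime degree. For each $i<l$ choose a finite prime of $K_i$ inert in $K_{i+1}$, and let $\Tt$ be the set of primes of $F_0$ below these. Apply Theorem~\ref{nvreal} with this $\Tt$, with $d=[E:F_0]$, and with the sum of the $AI(\eta\otimes\Sigma_E)$ for $\eta\in\Psi$. We obtain $\chi$ and $\tau_0=\boxplus_j\tau_j$.

Each $(\tau_j)_E$ is cuspidal. Otherwise some $(\tau_j)_{K_i}$ would be isomorphic to its twist by a non-trivial character of $\Gal(K_{i+1}/K_i)$ \cite{AC}. At the chosen inert prime, of residue degree $f$ over $w\in\Tt$, two eigenvalues of $t_w(\tau_j)^f$ would then differ by a root of unity of order $p=[K_{i+1}:K_i]$. Since $fp$ divides $d$, this contradicts (ii).

Hence there are cuspidal representations $\tau'_j$ over $F$ and characters $\eta_j\in\Psi$ with $(\tau'_j)_E=\eta_j\otimes(\chi\otimes\tau_j)_E$. The sum $\tau=\boxplus_j\tau'_j$ is unitary and has the required exponents. By (iii), \eqref{ai} and \S\ref{RS}, we have $L^S(1/2,\tau_E\times\Sigma_E)\ne0$. In a cyclic extension, the $L$-function of the base changes is a product of twists of the original $L$-function, all finite at $1/2$. So the non-vanishing descends step by step from $E$ to $F$. \qed

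\section{Rankin $L$-functions}

\subsection{}
Let $F$ be a solvable extension of a totally real field. Twisting the representations of Theorem~\ref{nvsolv} by elementary ones, we can place an exponent wherever we need it, at the cost of further exponents far away.

\begin{proposition}\label{complete}
Let $\pi$, $\rho$ be regular unitary cuspidal representations of classes $\frac12$ and $0$, with $L(1/2,\pi\times\rho)\ne0$. There is a separated pair $(\Pi,\Sigma)$ such that $\pi$ is a summand of $\Pi$, $\rho$ is a summand of $\Sigma$, and $L(1/2,\Pi\times\Sigma)\ne0$.
\end{proposition}

We first describe an operation on pairs of unitary sums with $L(1/2,\Pi\times\Sigma)\neq0$. Let $\theta$ be elementary. Apply Theorem~\ref{nvsolv} to $\theta\otimes\Sigma$, and replace $\Pi$ by $\Pi\boxplus(\theta\otimes\tau)$. Since
$$
L^S(s,(\theta\otimes\tau)\times\Sigma)=L^S(s,\tau\times(\theta\otimes\Sigma)),
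$$
the central value of the new pair is non-zero. We call this \emph{adjoining $\theta$ to $\Pi$}, and define in the same way the adjunction of $\theta$ to $\Sigma$. The degree increases by an odd multiple of $\deg\theta$. The new exponents are those of $\theta$, together with the \emph{clusters} $\Ex_\iota(\theta)+iR$ for $0<|i|\le k$.

Choose an integer $M$ such that all the exponents of $\pi$ and $\rho$ lie in the interval $(-M,M)$. At each adjunction we take $R>3M'+3$, where $M'\geq M$ bounds the absolute values of the exponents of $\theta$ and of the current pair. The clusters are then at distance more than $2$ from one another and from $[-M',M']$.

By Lemma~\ref{adm} there are sums $\Theta_1$, $\Theta_2$ of elementary representations such that, at every $\iota$,
$$
\Ex_\iota(\pi\boxplus\Theta_1)=(\tfrac12+\Z)\cap(-M,M),\qquad\Ex_\iota(\rho\boxplus\Theta_2)=\Z\cap(-M,M).
$$
Starting from $(\Pi,\Sigma)=(\pi,\rho)$, adjoin the summands of $\Theta_1$ to $\Pi$ and those of $\Theta_2$ to $\Sigma$, one at a time. The resulting sums are regular, and the degree of $\Sigma$ has the parity of $2M-1$. Condition (i) of Definition~\ref{defsep} holds within $(-M,M)$, where every point of $\frac12\Z$ is now occupied.

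Outside this interval it can fail only inside a cluster $\{iR-x,iR+x\}$ with $x=\frac12$. Such a cluster comes from a summand $\theta$ of $\Theta_1$ of degree $2$, so $F_1$ is totally real. For each summand of $\Theta_1$ of degree $2$, with its integers $k$ and $R$, and for each $i=1,\dots,k$, adjoin to $\Sigma$ an elementary representation with exponents $\pm iR$ at every $\iota$. This supplies the missing midpoints. They lie at distance more than $2$ from the other exponents of $\tilde\Sigma$. The points of the new clusters lie at distance more than $2$ from all the other exponents of the pair. So the sums are still regular, (i) holds everywhere, and the degree of $\Sigma$ remains odd. \qed

\subsection{}
Let $\pi$, $\rho$ be regular algebraic cuspidal representations of $\GL(r,\A)$, $\GL(t,\A)$, and let $s_0\in\frac{r+t}2+\Z$. Write $\pi=\pi^0[w/2]$ and $\rho=\rho^0[w'/2]$ with $\pi^0$, $\rho^0$ unitary, and put $s_1=s_0+(w+w')/2\in\frac12\Z$. By \S\ref{conj},
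$$
L(s_0,\pi\times\rho)=L(s_1,\pi^0\times\rho^0),\qquad L(s_0,a(\pi)\times a(\rho))=L(s_1,{}^a\pi^0\times{}^a\rho^0).
$$
If $s_1\ne1/2$, neither function has a zero there (\S\ref{RS}).

If $s_1=1/2$, the classes of $\pi^0$ and $\rho^0$ add up to $\frac{r+t}2-\frac{w+w'}2\equiv\frac12$ modulo $\Z$. Exchanging them if necessary, we may suppose $\pi^0$ of class $\frac12$ and $\rho^0$ of class $0$. Assume $L(1/2,\pi^0\times\rho^0)\ne0$, and let $(\Pi,\Sigma)$ be given by Proposition~\ref{complete}. Theorem~\ref{sep} shows that $L(1/2,{}^a\Pi\times{}^a\Sigma)\ne0$. This is a product of finite numbers, one of which is $L(1/2,{}^a\pi^0\times{}^a\rho^0)$. So the latter is non-zero. The converse follows on replacing $a$ by $a^{-1}$. We have proved:

\begin{theorem}\label{main}
Let $F$ be a solvable extension of a totally real field. Let $\pi$ and $\rho$ be regular algebraic cuspidal representations of $\GL(r,\A_F)$ and $\GL(t,\A_F)$, with $r,t\ge1$. For all $s_0\in\frac{r+t}2+\Z$ and all $a\in\Aut(\C)$,
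$$
L(s_0,\pi\times\rho)=0\iff L(s_0,a(\pi)\times a(\rho))=0 .
$$
\end{theorem}

\subsection{}\label{rem}
In this chapter the hypothesis on $F$ was used only through Theorem~\ref{nvsolv}. The Conjecture therefore holds over every number field for which the conclusion of that theorem is true. Taking $k=0$, it would be enough to know that every unitary sum has a twist by a character of finite order whose partial $L$-functions are non-zero at $1/2$. We cannot prove this. The construction of Chapter~3 requires discrete series at infinity, and we can transport it from a totally real field only where base change is known.

\end{document}
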